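\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The length of lemniscates between the problems\\ of Erd\H{o}s and Littlewood}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the greatest length of a lemniscate of a monic polynomial of degree at most $n$ whose level is at distance at least $\delta$ from the critical levels. For $e^{-n}\le\delta\le1$ it is $n^{\gamma}\ln^{1-\gamma}(e/\delta)$, where $\gamma<1/4$ is the Carleson--Jones exponent. For every monic polynomial of degree $n$, the levels in $[-1,1]$ at which the length exceeds $Cm^{1-\gamma}n^\gamma$ form a set of capacity at most $e^{-m}$, and this is sharp. As applications, we show that Littlewood's mean spherical derivative has the exact order $n^\gamma$, and that the largest $n$th coefficient of a bounded univalent function, or of a function in $\Sigma$, has the exact order $n^{\gamma-1}$.
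\end{abstract}

\noindent\textbf{Keywords:} lemniscate, length function, Littlewood's problem, Green lines, univalent functions.

\section{Introduction}

For a polynomial $P$ and $t\in\mathbb R$, let $E_P(t)$ be the lemniscate $\{z:\ln|P(z)|=t\}$, and let $|E_P(t)|$ be its length. The numbers $\ln|P(z)|\in[-\infty,\infty)$ with $P'(z)=0$ are the \emph{critical levels} of $P$. The letters $C,c$ denote positive absolute constants, and $X\asymp Y$ means $cY\le X\le CY$.

Two classical problems ask how large the length function $t\mapsto|E_P(t)|$ can be. The first concerns a single level. Erd\H{o}s, Herzog and Piranian \cite{EHP} asked whether $z^n-1$, for which $|E_P(0)|=2n+O(1)$, has the longest lemniscate among monic polynomials of degree $n$. Eremenko and Hayman \cite{EH} proved that $|E_P(0)|$ depends continuously on the coefficients and is at most $9.173n$. After a dilation this reads
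\begin{equation}\label{EHbound}
|E_P(t)|\le 9.173\,n\,e^{t/n}.
\end{equation}
Fryntov and Nazarov \cite{FN} obtained $2n+O(n^{7/8})$, and Tao \cite{Tao} proved the conjecture for large $n$. A computer-assisted proof for all $n$ has recently been given by Zhang \cite{Zh}.

The second problem concerns the average over levels. Littlewood \cite{Li} asked for the growth of
\[
\phi(n)=\sup_{\deg p=n}\int_{\D}\frac{|p'|}{1+|p|^2}\,dA ,
\]
where $\D$ is the unit disc and $p$ need not be monic. By the co-area formula, the integral is the average of the length of $E_p(t)\cap\D$ with weight $1/(2\cosh t)$. He noted that $\phi(n)\le\pi\sqrt n$. Lewis and Wu \cite{LW} lowered the exponent $1/2$, and Eremenko \cite{Er} showed that the true exponent is positive.

This exponent belongs to the theory of univalent functions. Let $\Sigma$ be the class of functions $F(\zeta)=\zeta+b_0+b_1\zeta^{-1}+\dots$ univalent in $|\zeta|>1$. Let $M(y)$ be the supremum over $F\in\Sigma$ of the length of the Green line $F(\{|\zeta|=e^y\})$, and put
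\[
\gamma=\limsup_{y\to0}\frac{\ln M(y)}{\ln(1/y)} .
\]
Let $B_n=\sup_\Sigma|b_n|$, and let $A_n$ be the supremum of $|a_n|$ over univalent maps $\sum a_kz^k$ of $\D$ into itself. Carleson and Jones \cite{CJ} proved that $nA_n$ and $nB_n$ are both $n^{\gamma+o(1)}$. Beliaev and Smirnov \cite{BS1} proved that $\phi(n)$ has the same exponent. The number $\gamma$ is the value at $1$ of the universal integral means spectrum of bounded univalent functions \cite{CJ,Mak}, and
\[
0.23<\gamma<1/4 .
\]
The lower bound is from \cite{BS2}. The upper bound is due to Binder, Ivrii, Prause and Smirnov \cite{BIPS}, after the proof of Brennan's conjecture in \cite{OAI}. Neither bound is used in our proofs.

So a lemniscate may have length of order $n$, although its average length is below $n^{1/4}$. Kuznetsova and Tkachev \cite{KT} located the peaks: the length function is logarithmically convex on every interval free of critical levels. It remains to ask how high and how wide these peaks can be. We answer this question up to absolute constants.

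\subsection{Main results}

\begin{definition}
For $\delta>0$, let $\Lambda_n(\delta)$ be the supremum of $|E_P(0)|$ over monic polynomials $P$ of degree between $1$ and $n$ that have no critical level in $(-\delta,\delta)$.
\end{definition}

The limiting case $\delta=0$ is the problem of Erd\H{o}s.

\begin{theorem}\label{th1}
For all $n\ge1$,
\[
\Lambda_n(\delta)\asymp
\begin{cases}
n, & 0<\delta\le e^{-n},\\[2pt]
n^{\gamma}\,\ln^{1-\gamma}(e/\delta), & e^{-n}\le\delta\le1,\\[2pt]
(n/\delta)^{\gamma}, & 1\le\delta\le n,\\[2pt]
1, & \delta\ge n.
\end{cases}
\]
\end{theorem}

The upper bounds come from estimates that need no assumption on the critical levels.

\begin{theorem}\label{th2}
Let $P$ be a monic polynomial of degree $n$.
\begin{enumerate}
\item[A)] Let $m\ge1$, and let $\mu$ be a probability measure on $[-1,1]$ such that
\begin{equation}\label{pot}
\int\ln^+\frac1{|t-\tau|}\,d\mu(t)\le m\qquad\text{for all }\tau\in\mathbb R .
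\end{equation}
Then $\displaystyle\int|E_P(t)|\,d\mu(t)\le Cm^{1-\gamma}n^\gamma$.
\item[B)] If $1\le\delta\le n$, then $\displaystyle\frac1{2\delta}\int_{-\delta}^{\delta}|E_P(t)|\,dt\le C(n/\delta)^\gamma$.
\end{enumerate}
Conversely, for $1\le m\le n$ there is a monic polynomial of degree at most $n$ that has no critical level in $(-e^{-m},e^{-m})$ and whose length function is at least $cm^{1-\gamma}n^\gamma$ on this whole interval.
\end{theorem}

\begin{corollary}\label{cap}
For every monic $P$ of degree $n$ and every $m\ge1$, the set
\[
X=\{t\in[-1,1]:\ |E_P(t)|\ge C_0\,m^{1-\gamma}n^\gamma\}
\]
has logarithmic capacity at most $e^{-m}$, and hence measure at most $4e^{-m}$. Here $C_0$ is an absolute constant.
\end{corollary}

\begin{proof}
The set $X$ is compact. Suppose that its capacity exceeds $e^{-m}$. By Frostman's theorem its equilibrium measure satisfies (\ref{pot}) with $m+\ln3$ in place of $m$. For large $C_0$ this contradicts Theorem~\ref{th2}A.
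\end{proof}

In particular, the levels in $[-1,1]$ with length comparable to that in the Erd\H{o}s problem have exponentially small measure. By the last assertion of Theorem~\ref{th2}, neither exponent in Corollary~\ref{cap} can be improved.

Bounds with absolute constants require the removal of the factors $n^{o(1)}$ from the results of \cite{CJ,BS1}. The quantity through which we do this is
\[
I_n=\sup_{P}I(P),\qquad I(P)=\int_{\{|P|<1\}}|P'|\,dA=\int_{-\infty}^0e^t|E_P(t)|\,dt ,
\]
the supremum being taken over monic polynomials of degree $n$.

\begin{theorem}\label{th3}
We have $M(y)\asymp y^{-\gamma}$ for $0<y\le1$, and for all $n\ge1$
\[
I_n\asymp\phi(n)\asymp nA_n\asymp nB_n\asymp n^\gamma .
\]
Moreover $I_n\le\pi nB_n$.
\end{theorem}

The last inequality is an equality for $n=1,2$, since $B_1=1$, $B_2=2/3$ and $I(z^n)=2\pi n/(n+1)$. We do not find the value of $\gamma$, nor sharp constants in Theorem~\ref{th1}.

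\begin{remark}
Several of our tools are borrowed. Lemma~\ref{super}, and with it the upper bound for $M(y)$, uses the composition of Carleson and Jones \cite{CJ}. Lemma~\ref{deform} is the deformation of critical values of Eremenko and Hayman \cite{EH}. A similar use of subharmonicity for Julia sets appears in \cite{BMS}, and the equality of the exponents for connected and disconnected sets has been announced by Binder and Jones. The kernels in Lemma~\ref{peak} are Dzyadyk's \cite{Dz}. Lemma~\ref{jensen} is the Jensen--Crofton argument of Donnelly and Fefferman \cite{DF}. The main new steps are a covering without logarithmic loss (Lemma~\ref{cover}) and its use to pass from continua to polynomials and back with only constant losses.
\end{remark}

\section{Proof of the main results}

\subsection{Preliminaries}\label{prelim}

Let $F\in\Sigma$, and let $K$ be the continuum omitted by $F$. Its Green function is defined by $g(F(\zeta))=\ln|\zeta|$ and $g=0$ on $K$. It is continuous and subharmonic in $\mathbb C$. We write $\ell_K(y)$ for the length of $\{g=y\}$, and $D(a,r)$ for the open disc with centre $a$ and radius $r$. We use the classical bounds
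\[
2\le\operatorname{diam}K\le4,\qquad K\subset\overline{D(b_0,2)},\qquad |F(\zeta)-\zeta-b_0|\le3 .
\]
In the distortion estimates below, the heights $y$ are bounded above by an absolute constant.

For $w=F(\zeta)$ and $y=\ln|\zeta|$ put
\[
d(w)=y\,|\zeta F'(\zeta)|=g(w)/|\nabla g(w)| .
\]
Integration of $|F''/F'|\le4/(|\zeta|-1)$ gives an absolute integer $\beta$ such that
\begin{equation}\label{dist}
|F'(\zeta_1)|\le C\Bigl(1+\frac{|\arg(\zeta_1/\zeta_2)|}{y}\Bigr)^{\beta}|F'(\zeta_2)|
\qquad\text{if }\ln|\zeta_1|\asymp\ln|\zeta_2|\asymp y .
\end{equation}
By this estimate and Koebe's quarter theorem, if $g(w)=y$ then
\begin{equation}\label{koebe}
y/2<g<2y\ \text{ in }D(w,c\,d(w)),\qquad \dist(w,\{g=2y\})\le C\,d(w).
\end{equation}

The \emph{nodes} of height $y$ are the points $F(e^{y+2\pi il/N})$, $0\le l<N$, where $N=\lceil1/y\rceil$. For small $c$ the discs $D(w,c\,d(w))$ about the nodes of height $y$ are disjoint, and $|\nabla g|\asymp y/d(w)$ in them. For every $w'$ with $g(w')=y$ there is a node $w$ of height $y$ with $d(w)\asymp d(w')$ and $|w-w'|\le Cd(w)$. It also follows from (\ref{dist}) that
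\begin{equation}\label{nodes}
\ell_K(y)\asymp\sum_{\text{nodes}}d(w),\qquad\text{and}\qquad \ell_K(y')\asymp\ell_K(y)\ \text{ if }y'\asymp y .
\end{equation}

We shall need Caccioppoli's inequality: if $u$ is subharmonic and $0\le u\le s$ in $D(a,2r)$, then
\begin{equation}\label{cacc}
\int_{D(a,r)}|\nabla u|^2\,dA\le Cs^2,\qquad\text{hence}\qquad\int_{D(a,r)}|\nabla u|\,dA\le Csr .
\end{equation}

Finally, a continuum can be opened so that it contains a disc. After a rigid motion, $\pm b\in K$, where $2b=\operatorname{diam}K$. Then $K\subset D(0,4)$. Put
\begin{equation}\label{jouk}
J(u)=\tfrac12(u+b^2/u),\qquad H=J^{-1}\circ F ,
\end{equation}
where $J^{-1}(w)=w+\sqrt{w^2-b^2}\sim2w$ at infinity. This branch is single-valued off $K$, so $H$ is univalent. If $|u|$ is small, then $|J(u)|>4$, and the branch takes the value $b^2/u$ at $J(u)$. Therefore $|H|\ge c$, and consequently $|H'|\ge c|F'|$.

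\begin{lemma}\label{super}
$M(y_1y_2)\ge c\,M(y_1)M(y_2)$ for $0<y_1,y_2\le1$.
\end{lemma}

\begin{proof}
Let $F_1,F_2\in\Sigma$ omit $K_1,K_2$. Form $H$ from $F_2$ as in (\ref{jouk}), and multiply it by an absolute constant so that $|H|\ge2$. The curve $\sigma=H(\{|\zeta|=e^{y_2}\})$ lies in $2\le|u|\le C$, and $|\sigma|\ge c\,\ell_{K_2}(y_2)$.

Let $N=\lceil1/y_1\rceil$. The function $H_N(\zeta)=H(\zeta^N)^{1/N}$ is univalent. It maps the circle $|\zeta|=e^{y_2/N}$ onto a curve of length at least $c|\sigma|$ on which $\ln|u|\asymp1/N$. This curve is invariant under rotation by $2\pi/N$, so each half-open sector of that angle carries the same share of its length. By (\ref{dist}), its image under $F_1$ has length at least $c\,\ell_{K_1}(1/N)\,\ell_{K_2}(y_2)$.

The leading coefficient of $F_1\circ H_N$ has modulus at most $C$. Dividing by it and using (\ref{nodes}), we obtain the lemma.
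\end{proof}

Thus $cM$ is supermultiplicative. It is unbounded, because non-rectifiable Jordan curves exist, and $M(y)\le Cy^{-1/2}$ by the area theorem. By Fekete's lemma and (\ref{nodes}), the upper limit defining $\gamma$ is a limit, $0<\gamma\le1/2$, and
\begin{equation}\label{Mupper}
M(y)\le Cy^{-\gamma},\qquad 0<y\le1 .
\end{equation}
We fix $\eps=\gamma/3$. Then $M(y)\ge cy^{-2\eps}$, and Lemma~\ref{super} gives
\begin{equation}\label{decay}
M(2^ks)\le C\,4^{-k\eps}M(s)\qquad(0<s\le1,\ k\ge0,\ 2^ks\le C).
\end{equation}
For $2^ks>1$ this follows directly from $M(s)\ge cs^{-2\eps}$.

\subsection{A covering lemma}

\begin{definition}
A node $w$ of height $y$ is \emph{tame} if
\[
g\le C_1R^{1/\eps}y\quad\text{in }D(w,R\,d(w))\quad\text{for every }R\ge1 .
\]
Let $T_K(y)$ be the sum of $d(w)$ over the tame nodes of height $y$, and put
\[
S_K(s)=\sum_{k\ge0,\ 2^ks\le y_0}2^{k\eps}\,T_K(2^ks).
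\]
The absolute constants $C_1$ and $y_0$ are fixed in the next proof.
\end{definition}

\begin{lemma}\label{cover}
For $0<s\le1$, the set $\{g\le s/2\}$ can be covered by finitely many discs $D(a_j,r_j)$ such that $g\le s$ in $D(a_j,4r_j)$ and $\sum r_j\le CS_K(s)$.
\end{lemma}

\begin{proof}
Let $g(z)\le s/2$, and write $\rho(y)=\dist(z,\{g\ge y\})$. Among the heights $y=2^ks$, $k\ge0$, choose one that maximizes $y^\eps/\rho(y)$. Since $\rho(y)=e^y+O(1)$, and one of these heights lies in $[1,2)$, the maximum is attained at a height not exceeding an absolute constant $y_0$. For this $y$,
\begin{equation}\label{choice}
\rho(s)\ge2^{-k\eps}\rho(y),\qquad \rho(2^jy)\ge2^{j\eps}\rho(y)\quad(j\ge0).
\end{equation}

Let $w'$ be a point of $\{g=y\}$ nearest to $z$. Since $g(z)\le y/2$, the first part of (\ref{koebe}) gives $\rho(y)\ge c\,d(w')$. The second part gives
\[
2^\eps\rho(y)\le\rho(2y)\le\rho(y)+C\,d(w').
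\]
Hence $\rho(y)\asymp d(w')$. So there is a node $w$ of height $y$ with $d(w)\asymp\rho(y)$ and $|z-w|\le Cd(w)$.

The disc $D(w,Rd(w))$ lies in $D(z,2^{j\eps}\rho(y))$ as soon as $2^{j\eps}\ge CR$. By (\ref{choice}), $g<2^jy$ there. Thus $w$ is tame for a suitable $C_1$.

We have assigned to each $z$ an integer $k$ and a tame node $w$ of height $2^ks$. The points assigned to one pair $(k,w)$ lie in $D(w,Cd(w))$. By (\ref{choice}), each of them has distance at least $4r$ from $\{g\ge s\}$, where $r=c\,2^{-k\eps}d(w)$. A maximal $r$-separated subset of them has at most $C4^{k\eps}$ elements. The discs of radius $r$ about these elements cover all the points in question, and their radii add up to at most $C2^{k\eps}d(w)$. It remains to sum over $(k,w)$.
\end{proof}

By (\ref{nodes}) and (\ref{decay}), the $k$th term of $S_K(s)$ is at most $C2^{-k\eps}M(s)$. By the co-area formula, (\ref{cacc}) and Lemma~\ref{cover},
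\[
s\,\ell_K(s)\le C\int_{\{s/4<g<s/2\}}|\nabla g|\,dA\le Cs\sum r_j .
\]
Therefore
\begin{equation}\label{S}
c\,\ell_K(s)\le S_K(s)\le CM(s).
\end{equation}
The geometric decay of the terms has one more consequence.
\begin{quote}
$(*)$\quad If $S_K(s)\ge c_1M(s)$, then $T_K(2^ks)\ge c_2M(s)$ for some $k\le k_0$ with $2^ks\le y_0$. Here $c_2>0$ and $k_0$ depend only on $c_1$.
\end{quote}

\subsection{Polynomial lemniscates}

Suppose that $P$ is monic of degree $n$ and that all its critical levels are at most $a$. Then $\{\ln|P|\le a\}$ is a continuum of capacity $e^{a/n}$, with Green function $(\ln|P|-a)^+/n$. The next lemma reduces our problems to this case.

\begin{lemma}\label{deform}
Let $\mu$ be a finite measure on $(-\infty,a]$. Among monic polynomials of degree $n$, the functional $\Phi(P)=\int|E_P(t)|\,d\mu(t)$ is maximized by a polynomial whose critical levels are all at most $a$.
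\end{lemma}

\begin{proof}
We may restrict ourselves to polynomials whose zeros have sum $0$. By \cite[Lemma~4]{EH} and (\ref{EHbound}), $\Phi$ is continuous and bounded. Put
\[
V(P)=\sum_{P'(z)=0}(\ln|P(z)|-a)^+ ,
\]
counting multiplicities. This function is continuous. Its sublevel sets are compact, because a bound on the critical levels places all zeros in a continuum of bounded diameter.

Fix $\eta>0$. Among the maximizers of $\Phi-\eta V$ choose one, $P$, with the least $V$. We claim that $V(P)=0$. Otherwise $P$ has a critical value $v$ with $|v|>e^a$. Take a smooth function $\chi$ that equals $1$ near $v$ and is supported in a small disc about $v$. The closed disc is to lie in $|w|>e^a$ and contain no other critical value.

For small complex $\lambda$, the map $P+\lambda\,\chi\circ P$ is quasiregular. Its Beltrami coefficient has compact support and is holomorphic in $\lambda$. Let $h_\lambda(z)=z+O(1/z)$ be the quasiconformal homeomorphism with the same coefficient. It is holomorphic in $\lambda$ \cite[Ch.~5]{AIM}. Then
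\[
P_\lambda=(P+\lambda\,\chi\circ P)\circ h_\lambda^{-1}
\]
is a polynomial of the form $z^n+O(z^{n-2})$. Its critical values are those of $P$, with $v$ replaced by $v+\lambda$. So $V(P_\lambda)$ is harmonic and non-constant in $\lambda$.

For $t\le a$, the map $h_\lambda$ is conformal near $E_P(t)$ and carries it onto $E_{P_\lambda}(t)$. Hence
\[
\Phi(P_\lambda)=\int\int_{E_P(t)}|h_\lambda'(z)|\,|dz|\,d\mu(t)
\]
is subharmonic in $\lambda$. By the maximum principle, every $P_\lambda$ with small $\lambda$ maximizes $\Phi-\eta V$. Some of them have smaller $V$ than $P$, a contradiction.

Thus $\Phi-\eta V\le\max_{\{V=0\}}\Phi$ everywhere. Let $\eta\to0$.
\end{proof}

\begin{lemma}\label{local}
Let $N\ge1$ be an integer. Suppose that $f$ is a polynomial of degree less than $N$, or that $f$ is holomorphic with $|f|\le e^N$ in $D(a,4r)$. Then
\[
\int_{D(a,r)\cap\{|f|\le1\}}|f'|\,dA\le C\,r\,I_N .
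\]
\end{lemma}

\begin{proof}
Assume $a=0$ and $r=1$. Let $p$ be the Taylor polynomial of $f$ of order $N-1$, plus $(z/2)^N$. In the second case the $j$th Taylor coefficient of $f$ is at most $e^N4^{-j}$ in modulus. So in both cases $|p-f|+|p'-f'|\le C$ in $\D$. Since $p$ has leading coefficient $2^{-N}$, a dilation gives
\[
\int_{\{|p|<R\}}|p'|\,dA\le2R^{1+1/N}I_N .
\]
Take $R=C+2$ and use $I_N\ge I(z^N)\ge\pi$.
\end{proof}

Next we replace a continuum by a polynomial, losing only a constant factor.

\begin{lemma}\label{peak}
For $0<y\le y_0$ there is a polynomial $Q$ of degree at most $C_2/y$, with $C_2$ absolute, such that
\[
|Q|\le1\ \text{ on }K'=\{g\le y/2\},\qquad \int_{K'}|Q'|\,dA\ge c\,T_K(y).
\]
\end{lemma}

\begin{proof}
Let $A\ge1$ be a large absolute constant and $N=\lceil A/y\rceil$. Let $\Theta(\theta)$ be the multiple of $(\sin(N\theta/2)/\sin(\theta/2))^{2\beta+4}$ with integral $1$ over $[-\pi,\pi]$. It is a trigonometric polynomial of degree at most $CN$, and
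\[
\int_{-\pi}^{\pi}|\theta|^l\,\Theta(\theta)\,d\theta\le CN^{-l},\qquad 0\le l\le2\beta+1 .
\]
For a tame node $w=F(\zeta)$ of height $y$, write $d=d(w)$ and put
\[
\pi_w(z)=d\int_{-\pi}^{\pi}\frac{\Theta(\theta)\,d\theta}{F(\zeta e^{i\theta})-z},\qquad z\in K'.
\]
In the Laurent expansion of $1/(F(\zeta)-z)$, the coefficient of $\zeta^{-j-1}$ is a polynomial in $z$ of degree $j$. So $\pi_w$ is a polynomial of degree at most $CN$.

By (\ref{dist}) and (\ref{koebe}), for $z\in K'$,
\[
|F(\zeta e^{i\theta})-w|\le Cd\,\frac{|\theta|}{y}\Bigl(1+\frac{|\theta|}y\Bigr)^{\beta},\qquad
|F(\zeta e^{i\theta})-z|\ge cd\Bigl(1+\frac{|\theta|}y\Bigr)^{-\beta}.
\]
Consequently
\begin{equation}\label{approx}
\Bigl|\frac{w-z}{d}\,\pi_w(z)-1\Bigr|
\le\int_{-\pi}^{\pi}\Theta(\theta)\,\frac{|F(\zeta e^{i\theta})-w|}{|F(\zeta e^{i\theta})-z|}\,d\theta\le\frac CA .
\end{equation}

Put $p=\lceil2/\eps\rceil+1$ and $q_w=\pi_w^{\,p}$. Let $D_w$ be the disc of radius $cd$ about $F(\zeta e^{-3y/4})$. For small $c$ these discs are disjoint and lie in $K'$, and $|w-z|\asymp d$ in $D_w$. By (\ref{approx}), $q_w$ differs from $(d/(w-z))^p$ by at most $C/A$ in $D_w$. If $A$ is large enough, Cauchy's estimate gives $|q_w'|\ge c/d$ in the concentric disc of half the radius. Thus
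\begin{equation}\label{gain}
\int_{D_w}|q_w'|\,dA\ge c\,d(w).
\end{equation}

We claim that $\sum_w|q_w|\le C$ on $K'$, the sum being over the tame nodes of height $y$. Fix $z\in K'$ and $R\ge1$, and consider the tame nodes with $|w-z|\le R\,d(w)$. Let $w_0$ be one with the largest $d$. The disjoint discs $D(w,c\,d(w))$ about all these nodes lie in $D(w_0,3Rd(w_0))$, and the integral of $|\nabla g|^2$ over each of them is at least $cy^2$. Since $w_0$ is tame, (\ref{cacc}) gives
\[
\int_{D(w_0,3Rd(w_0))}|\nabla g|^2\,dA\le CR^{2/\eps}y^2 .
\]
So there are at most $CR^{2/\eps}$ such nodes. Also $|w-z|\ge c\,d(w)$ for every node, by (\ref{koebe}). Grouping the nodes by the dyadic size of $|w-z|/d(w)$, we get
\[
\sum_w|q_w(z)|\le C\sum_w\Bigl(\frac{d(w)}{|w-z|}\Bigr)^p\le C\sum_{j\ge0}2^{j(2/\eps-p)}\le C ,
\]
as claimed.

Finally let $Q=\sum_w\pm q_w$, with independent random signs. At each point the expectation of $|Q'|$ is at least $\max_w|q_w'|$. By (\ref{gain}), some choice of signs gives $\int_{K'}|Q'|\,dA\ge cT_K(y)$. Dividing $Q$ by an absolute constant completes the proof.
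\end{proof}

\begin{proposition}\label{power}
We have $M(y)\asymp y^{-\gamma}$ for $0<y\le1$, and $I_n\asymp n^\gamma$. For every $n$ there is a monic polynomial $Q_n$ of degree $n$, with all critical levels at most $0$, such that $I(Q_n)=I_n$ and
\begin{equation}\label{Qn}
|E_{Q_n}(t)|\asymp n^\gamma\qquad(1/2\le t\le3).
\end{equation}
\end{proposition}

\begin{proof}
We first show that $I_n\ge cM(1/n)$. Put $s=(C_2+1)/n$. If $s>1$, the inequality follows from $I_n\ge\pi$. Otherwise choose $K$ with $\ell_K(s)\ge M(s)/2$. By (\ref{S}) and $(*)$, we have $T_K(y)\ge cM(s)$ for some $y\in[s,y_0]$. The polynomial of Lemma~\ref{peak} has degree less than $n$, and $K'$ lies in a disc of radius $C$. So Lemma~\ref{local} gives
\[
I_n\ge cT_K(y)\ge cM(1/n).
\]

By Lemma~\ref{deform}, with $d\mu=e^tdt$ on $(-\infty,0]$, there is a polynomial $Q_n$ with $I(Q_n)=I_n$ and all critical levels at most $0$. Now let $K=\{|Q_n|\le1\}$, so that $g=\frac1n\ln^+|Q_n|$. For an integer $1\le m\le n$, cover $K$ by Lemma~\ref{cover} with $s=m/n$. Then $|Q_n|\le e^m$ in each $D(a_j,4r_j)$. Lemma~\ref{local} and (\ref{S}) yield
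\begin{equation}\label{sub}
I_n\le C\,S_K(m/n)\,I_m\le C\,M(m/n)\,I_m .
\end{equation}

With $m=1$ we obtain $I_n\asymp M(1/n)$, since $I_1=\pi$. With $n=n_1n_2$ and $m=n_2$ we then obtain
\[
M\bigl(1/(n_1n_2)\bigr)\le C\,M(1/n_1)\,M(1/n_2).
\]
Hence $M(n^{-j})\le(CM(1/n))^j$. Taking $j$th roots and letting $j\to\infty$ gives $n^\gamma\le CM(1/n)$. Together with (\ref{Mupper}) and (\ref{nodes}), this proves the first two assertions.

Finally, (\ref{sub}) with $m=1$ shows that $S_K(1/n)\ge cM(1/n)$. By $(*)$ and (\ref{nodes}), $\ell_K(1/n)\ge cM(1/n)$. Since $|E_{Q_n}(t)|=\ell_K(t/n)$ for $t>0$, this proves (\ref{Qn}).
\end{proof}

\subsection{Proofs of Theorems \ref{th1} and \ref{th2}}

\begin{lemma}\label{jensen}
Let $m\ge1$, and let $\mu$ be a probability measure on $[-1,1]$ satisfying (\ref{pot}). If $P$ is a non-constant polynomial with $|P|\le e^{m+1}$ in $D(a,4r)$, then
\[
\int|E_P(t)\cap D(a,r)|\,d\mu(t)\le Cmr .
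\]
\end{lemma}

\begin{proof}
Assume $a=0$ and $r=1$. Write a line meeting $\D$ as $x\mapsto z_0+e^{i\theta}x$, where $z_0$ is its point nearest to $0$. Its intersections with $E_P(t)\cap\D$ correspond to zeros in $[-1,1]$ of
\[
G_t(x)=P(z_0+e^{i\theta}x)\,\overline{P(z_0+e^{i\theta}\bar x)}-e^{2t}.
\]
This function is holomorphic, and $|G_t|\le2e^{2m+2}$ for $|x|\le3$ and $|t|\le1$. With $\tau=\ln|P(z_0)|$ we have
\[
|G_t(0)|=|e^{2\tau}-e^{2t}|\ge c\min(1,|t-\tau|).
\]
By Jensen's formula, the number of intersections is at most $C(m+\ln^+(1/|t-\tau|))$. By (\ref{pot}), its $\mu$-average is at most $Cm$, for every line. Crofton's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Suppose that the critical levels of $P$ are at most $a$, where $0\le a\le n$, and let $1\le m\le n$. Dilate the continuum $\{\ln|P|\le a\}$ to capacity $1$ and apply Lemma~\ref{cover} with $s=m/n$. By (\ref{S}) and (\ref{Mupper}), this continuum is covered by discs $D(a_j,r_j)$ with
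\begin{equation}\label{polycover}
\ln|P|\le a+m\ \text{ in }D(a_j,4r_j),\qquad \sum r_j\le C(n/m)^\gamma .
\end{equation}

A) For $m>n$ the assertion follows from (\ref{EHbound}). For $m\le n$, Lemma~\ref{deform} allows us to assume that the critical levels are at most $1$. Use (\ref{polycover}) with $a=1$, and apply Lemma~\ref{jensen} in each disc. We get
\[
\int|E_P(t)|\,d\mu(t)\le Cm\sum r_j\le Cm^{1-\gamma}n^\gamma .
\]

B) By Lemma~\ref{deform} we may assume that the critical levels are at most $\delta$. Use (\ref{polycover}) with $a=m=\delta$. The subharmonic function $u=(\ln|P|+\delta)^+$ is at most $3\delta$ in the enlarged discs. By the co-area formula and (\ref{cacc}),
\[
\int_{-\delta}^\delta|E_P(t)|\,dt\le\sum_j\int_{D(a_j,r_j)}|\nabla u|\,dA\le C\delta\,(n/\delta)^\gamma .
\]

We turn to the examples. Both are built from an integer $1\le j\le n$ and the polynomial $Q=Q_k$ of Proposition~\ref{power}, where $k=\lfloor n/j\rfloor$. They have degree $jk\le n$. They become monic after a dilation of $z$ by a factor between $1$ and $e^2$, which changes lengths by a bounded factor.

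The first example is $P=(Q/e^2)^j$. Its critical levels are at most $-2j$, and $E_P(t)=E_Q(2+t/j)$. By (\ref{Qn}),
\begin{equation}\label{ex1}
|E_P(t)|\asymp(n/j)^\gamma\qquad(|t|\le j).
\end{equation}
With $j=1$ this proves the last assertion of the theorem for $m<3$.

For $3\le m\le n$ put $j=\max(2,\lfloor m/2\rfloor)$ and $\eta=3^{-j}$. Then $j\asymp m$ and $e^{-m}\le\eta/2$. The second example is
\[
P=(Q/3)^j-1-2\eta .
\]
At a critical point of $P$, either $Q=0$ or $Q'=0$, so $|Q|\le1$ and $|P|\ge1+\eta$. Hence all critical levels of $P$ are at least $\eta/2\ge e^{-m}$.

Let $|t|<e^{-m}$. Then $E_P(t)=Q^{-1}(\sigma)$, where
\[
\sigma=\{w:\ |(w/3)^j-1-2\eta|=e^t\}.
\]
On the circle $|u-1-2\eta|=e^t$, the modulus $|u|$ takes all values between $3\eta$ and $1$. Since $(2/3)^j\ge4\eta$, the set $\sigma$ meets every circle $|w|=\varrho$, $2\le\varrho\le3$, in at least $j$ points. So its part in the annulus $2\le|w|\le3$ has length at least $j$.

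Let $F\in\Sigma$ satisfy $Q(F(\zeta))=\zeta^k$. For $w$ in this annulus, (\ref{dist}) and (\ref{Qn}) give
\[
\sum_{Q(z)=w}\frac1{|Q'(z)|}=\frac1{k|w|}\sum_{\zeta^k=w}|\zeta F'(\zeta)|\asymp k^\gamma .
\]
Integrating over $\sigma$, we obtain $|E_P(t)|\ge cjk^\gamma\ge cm^{1-\gamma}n^\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $P$ be monic of degree $n'\le n$, with no critical level in $(-\delta,\delta)$. By the theorem of Kuznetsova and Tkachev \cite[Theorem~2]{KT}, $|E_P(t)|$ is convex on this interval. So $|E_P(0)|$ is at most the average of the length function over any subinterval centred at $0$.

For $\delta\le1$, the uniform probability measure on $[-\delta,\delta]$ satisfies (\ref{pot}) with $m=\ln(e/\delta)$. The first two upper bounds therefore follow from (\ref{EHbound}) and Theorem~\ref{th2}A. For $\delta\ge1$, apply Theorem~\ref{th2}B with $\min(\delta,n')$ in place of $\delta$.

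For $\delta\le1/e$, the lower bound is the last assertion of Theorem~\ref{th2} with $m=\min(n,\ln(1/\delta))$. For $1/e\le\delta\le n$, use (\ref{ex1}) with $j=\lceil\delta\rceil$. For $\delta\ge n$, take $P(z)=z$.
\end{proof}

\section{Applications}

Proposition~\ref{power} contains the assertions of Theorem~\ref{th3} about $M(y)$ and $I_n$. We now prove the remaining ones.

\subsection{Littlewood's problem}

Let $p$ be any polynomial of degree $n$. Lemma~\ref{local}, applied to $2^{-j}p$, gives
\[
\int_{\D\cap\{|p|\le2^j\}}|p'|\,dA\le C\,2^jI_{n+1}\qquad(j\ge0).
\]
Multiplying by $4^{-j}$ and summing, we obtain $\phi(n)\le CI_{n+1}\le Cn^\gamma$.

Conversely, the continuum $\{|Q_n|\le1\}$ lies in a closed disc of radius $2$, with centre $b_0$ say. The polynomial $p(z)=Q_n(b_0+2z)$ then shows that $\phi(n)\ge I_n/4$. Hence $\phi(n)\asymp n^\gamma$.

\subsection{Level sets of subharmonic functions}

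\begin{corollary}\label{subh}
Let $u$ be continuous and subharmonic in $D(0,4)$, with $0\le u\le1$. Then
\[
\int_{\D\cap\{u<s\}}|\nabla u|\,dA\le Cs^{1-\gamma},\qquad0<s\le1 .
\]
\end{corollary}

\begin{proof}
Let $\kappa=2/\ln2$. The function $\max(u,\kappa\ln|z/2|)$ equals $u$ in $\D$ and equals $\kappa\ln|z/2|$ for $3\le|z|<4$. So it extends subharmonically to the plane. The extension is $\kappa(U-\ln2)$, where $U(z)=\int\ln|z-w|\,d\nu(w)$ for a probability measure $\nu$ supported in $\overline{D(0,3)}$.

Choose monic polynomials $P_n$ of degree $n$, with zeros in this disc, whose normalized zero counting measures converge weakly to $\nu$. Put $U_n=\frac1n\ln|P_n|$. Then $U_n\to U$ and $\nabla U_n\to\nabla U$ in $L^1_{\rm loc}$. For $n\ge1/s$, apply Theorem~\ref{th2}B to $2^{-n}P_n(2z)$ with $\delta=ns$. By the co-area formula,
\[
\int_{\{|U_n-\ln2|<s\}}|\nabla U_n|\,dA\le Cs^{1-\gamma}.
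\]
Fatou's lemma, along a subsequence converging almost everywhere, gives the same bound for $U$. Since $\kappa>1$, the corollary follows.
\end{proof}

\subsection{Coefficients of univalent functions}

\emph{Upper bounds.} Cauchy's formula for $F'$ on $|\zeta|=e^{1/n}$ gives
\[
nB_n\le\frac e{2\pi}M(1/n)\le Cn^\gamma .
\]

Let $f=\sum a_kz^k$ be a univalent map of $\D$ into itself. Let $u$ be the Green function of $f(\D)$ with pole $a_0$, extended by $0$. It is continuous and subharmonic away from $a_0$, and $u(w)\le\ln^+(2/|w-a_0|)$.

For $j\ge0$, cover the annulus $2^{-j}\le|w-a_0|\le2^{1-j}$ by a bounded number of discs of radius $2^{-j}/8$ centred in it. We have $u\le j+2$ in the concentric discs of four times that radius. By Corollary~\ref{subh},
\[
\int_{\{u<1/n\}}|\nabla u|\,dA\le C\sum_{j\ge0}2^{-j}(j+2)^\gamma\,n^{\gamma-1}\le Cn^{\gamma-1}.
\]
So for some $y\in(0,1/n)$ the curve $f(\{|z|=e^{-y}\})$ has length at most $Cn^\gamma$. Cauchy's formula gives $nA_n\le Cn^\gamma$.

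\medskip
\emph{The lower bound in $\Sigma$.} Let $Q=Q_n$ and $K=\{|Q|\le1\}$, and let $F\in\Sigma$ satisfy $Q(F(\zeta))=\zeta^n$. For a compactly supported measurable $\nu$ with $|\nu|\le1$, and for $|\lambda|<1$, let $h_\lambda(w)=w+O(1/w)$ be the quasiconformal homeomorphism with Beltrami coefficient $\lambda\nu$. It is holomorphic in $\lambda$, and
\begin{equation}\label{var}
\partial_\lambda h_\lambda(w)\big|_{\lambda=0}=\frac1\pi\int\frac{\nu(v)}{w-v}\,dA(v);
\end{equation}
see \cite[Ch.~5]{AIM}.

Take $\nu=\overline{Q'}/|Q'|$ on $K$ and $\nu=0$ elsewhere. Then $h_\lambda\circ F\in\Sigma$, so its coefficient $b_n(\lambda)$ is holomorphic and bounded by $B_n$ in $\D$. For $v\in K$, the coefficient of $\zeta^{-n}$ in $1/(F(\zeta)-v)$ is
\[
\frac1{2\pi i}\oint\frac{\zeta^{n-1}d\zeta}{F(\zeta)-v}
=\frac1{2\pi in}\oint\frac{Q'(w)\,dw}{w-v}=\frac{Q'(v)}n .
\]
By (\ref{var}), $b_n'(0)=I_n/(\pi n)$. Cauchy's inequality gives $I_n\le\pi nB_n$, and therefore $nB_n\asymp n^\gamma$.

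\medskip
\emph{The lower bound for bounded functions.} After a rigid motion, which keeps $Q$ monic up to a unimodular factor that we divide out, form $J$ and $H$ as in (\ref{jouk}). The set $K^*=J^{-1}(K)$, meaning the full preimage, is omitted by $H$. It lies in an annulus $c\le|u|\le C$ and is invariant under $u\mapsto b^2/u$. Write
\[
Q(J(u))=R(u)+R(b^2/u),
\]
where $R$ is a polynomial. Using the symmetry, and then $|J'|\le C$ on $K^*$, we find
\begin{equation}\label{R}
\int_{K^*}|R'|\,dA\ge c\int_{K^*}|(Q\circ J)'|\,dA\ge cI_n .
\end{equation}
As above, for $v\in K^*\cup\{0\}$ the coefficient of $\zeta^{-n}$ in $1/(H(\zeta)-v)$ is $R'(v)/n$.

Let $\nu$ be supported in $K^*$, and for $|\lambda|\le1/2$ put
\[
f_\lambda(1/\zeta)=\frac1{h_\lambda(H(\zeta))-h_\lambda(0)} .
\]
These functions are univalent in $\D$. They are bounded by an absolute constant, because $|H|\ge c$ and the maps $h_\lambda$ belong to a fixed compact family of homeomorphisms. So the $n$th coefficient $a_n(\lambda)$ of $f_\lambda$ is holomorphic and bounded by $CA_n$. From (\ref{var}),
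\[
\partial_\lambda f_\lambda\big|_{\lambda=0}=-\frac1\pi\int_{K^*}\frac{\nu(v)}{v^2}\Bigl(\frac1{H-v}-\frac1H\Bigr)dA(v).
\]
Consequently
\[
a_n(0)=\frac{R'(0)}n,\qquad a_n'(0)=-\frac1{\pi n}\int_{K^*}\nu(v)\,\frac{R'(v)-R'(0)}{v^2}\,dA(v).
\]
Choose $\nu$ so that the last integrand is non-negative and $|\nu|=1$ on $K^*$. Then both $|R'(0)|$ and $\int_{K^*}|R'-R'(0)|\,dA$ are at most $CnA_n$. By (\ref{R}), $I_n\le CnA_n$. This completes the proof of Theorem~\ref{th3}.\qed

\begin{thebibliography}{99}

\bibitem{AIM} Astala, K., Iwaniec, T., Martin, G.: Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane. Princeton University Press, 2009

\bibitem{BS1} Beliaev, D., Smirnov, S.: On Littlewood's constants. \textit{Bull. London Math. Soc.} \textbf{37}, 719--726 (2005)

\bibitem{BS2} Beliaev, D., Smirnov, S.: Random conformal snowflakes. \textit{Ann. of Math.} \textbf{172}, 597--615 (2010)

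\bibitem{BIPS} Binder, I., Ivrii, O., Prause, I., Smirnov, S.: Brennan's conjecture and the universal integral means spectrum. arXiv:2610.23853 (2026)

\bibitem{BMS} Binder, I., Makarov, N., Smirnov, S.: Harmonic measure and polynomial Julia sets. \textit{Duke Math. J.} \textbf{117}, 343--365 (2003)

\bibitem{CJ} Carleson, L., Jones, P.W.: On coefficient problems for univalent functions and conformal dimension. \textit{Duke Math. J.} \textbf{66}, 169--206 (1992)

\bibitem{DF} Donnelly, H., Fefferman, C.: Nodal sets of eigenfunctions on Riemannian manifolds. \textit{Invent. Math.} \textbf{93}, 161--183 (1988)

\bibitem{Dz} Dzyadyk, V.K., Shevchuk, I.A.: Theory of Uniform Approximation of Functions by Polynomials. De Gruyter, Berlin, 2008

\bibitem{EHP} Erd\H{o}s, P., Herzog, F., Piranian, G.: Metric properties of polynomials. \textit{J. Analyse Math.} \textbf{6}, 125--148 (1958)

\bibitem{Er} Eremenko, A.: Lower estimate in Littlewood's conjecture on the mean spherical derivative of a polynomial and iteration theory. \textit{Proc. Amer. Math. Soc.} \textbf{112}, 713--715 (1991)

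\bibitem{EH} Eremenko, A., Hayman, W.: On the length of lemniscates. \textit{Michigan Math. J.} \textbf{46}, 409--415 (1999)

\bibitem{FN} Fryntov, A., Nazarov, F.: New estimates for the length of the Erd\H{o}s--Herzog--Piranian lemniscate. arXiv:0808.0717 (2008)

\bibitem{KT} Kuznetsova, O.S., Tkachev, V.G.: Length functions of lemniscates. \textit{Manuscripta Math.} \textbf{112}, 519--538 (2003)

\bibitem{LW} Lewis, J.L., Wu, J.-M.: On conjectures of Arakelyan and Littlewood. \textit{J. Analyse Math.} \textbf{50}, 259--283 (1988)

\bibitem{Li} Littlewood, J.E.: On some conjectural inequalities, with applications to the theory of integral functions. \textit{J. London Math. Soc.} \textbf{27}, 387--393 (1952)

\bibitem{Mak} Makarov, N.G.: Fine structure of harmonic measure. \textit{St. Petersburg Math. J.} \textbf{10}, 217--268 (1999)

\bibitem{OAI} OpenAI: Brennan's conjecture and sharp inverse-square integral means. Preprint, github.com/openai/math (2026)

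\bibitem{Tao} Tao, T.: The maximal length of the Erd\H{o}s--Herzog--Piranian lemniscate in high degree. arXiv:2512.12455 (2025)

\bibitem{Zh} Zhang, T.: A proof of the Erd\H{o}s--Herzog--Piranian lemniscate conjecture. arXiv:2611.12830 (2026)

\end{thebibliography}

\end{document}
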